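\documentclass[a4paper]{amsart}
\usepackage[a4paper,width=150mm,top=25mm,bottom=35mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\lp}{\preccurlyeq}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}

\title{On the size of Whittaker new vectors and newforms for $GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove sharp bounds for the Whittaker new vectors of generic unitary representations of $GL_n$ over any $p$-adic field. For odd $n$ the supremum is the conductor raised to the power $(n-1)^2/8$, up to logarithms. We deduce that for odd $n\geq 7$ every arithmetically normalised Hecke--Maa\ss\ newform of bounded eigenvalue and arbitrary level $N$ has sup-norm $N^{(n-1)^2/8+o(1)}$. For even $n\geq 6$ we find the best possible exponent.
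\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cusp form is at least as large as its Whittaker function, so the peaks of local special functions limit what can be true in the sup-norm problem. For $GL_2(\mathbb{R})$ the relevant peak is the transition range of the $K$-Bessel function. Brumley and Templier \cite{BT} found much higher peaks for $GL_n(\mathbb{R})$. Upper bounds are given in \cite{BHM,FT}, but they do not yet match.

At a ramified prime the role of the spherical vector is played by the new vector $W_\pi$. For $GL_2$, Templier \cite{Te} and Saha \cite{Sa} showed that it can be as large as the fourth root of the conductor. Assing \cite{As} then bounded it for all types of representations in odd residual characteristic, using stationary phase, and found that its size depends delicately on $\pi$. He asked what happens for other groups, and expected his case by case method to be impractical for $GL_n$ with $n\geq3$. For these groups the values of $W_\pi$ on the diagonal torus are known \cite{Ma,Mi}, but the large values lie elsewhere.

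The global problem in the level aspect is well developed for $n=2$. There the bound $N^{1/4+\epsilon}$ is known for squarefree level and trivial character \cite{KNS}, and in the highly ramified setting of \cite{Co}, where it is sharp. In higher rank the closest work we know is that of Toma \cite{To}, who treats prime level in the bulk of the space.

In this paper we answer Assing's question for $GL_n$, and we determine the optimal level exponent in the global sup-norm problem for all $n\geq6$. We use no construction of supercuspidal representations, so wild ramification and the prime $2$ need no separate treatment.

\subsection{The main results}

Put $w_i=(i-1)(n-i)$ and $w=\max_iw_i=\lfloor (n-1)^2/4\rfloor$. A generic unitary representation is induced from twists of square-integrable representations by $|\det|^{e_i}$, where $|e_i|\leq\theta$ for some $\theta<\frac12$.

\begin{theorem}\label{th:local}
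Let $n\geq3$, and let $F$ be a $p$-adic field with $q$ residue classes. Let $\pi$ be a generic irreducible unitary representation of $GL_n(F)$ of log-conductor $c\geq1$, and normalise $W_\pi(1)=1$. Then
\[
q^{cw/2}\leq\sup_g|W_\pi(g)|\ll_{n,\theta}c^{O_n(1)}\,q^{cw/2}\cdot
\begin{cases}1&\text{if $n$ is odd,}\\ q^{\frac12\lfloor c/2\rfloor}&\text{if $n$ is even.}\end{cases}
\]
For even $n$ the upper bound is attained, up to the power of $c$, whenever $q>2$ and the central character has log-conductor $c$.
\end{theorem}

Thus for odd $n$ the size depends only on the conductor, in contrast with $n=2$.

Now let $\pi$ be a unitary cuspidal representation of $GL_n(\A_\Q)$ of conductor $N$. Suppose that $\pi_\infty$ is spherical, trivial on the centre, and has Laplace eigenvalue at most $T$. The newform $\phi\in\pi$ is the form with Whittaker function $W_\infty\prod_pW_{\pi_p}$, where $W_\infty$ is a spherical unit vector. Nothing is assumed about the factorisation of $N$ or the conductor of the central character.

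\begin{theorem}\label{th:global}
If $n\geq7$ is odd, then
\[
N^{\frac{(n-1)^2}{8}}\ll_{n,T}\|\phi\|_\infty\ll_{n,T,\epsilon}N^{\frac{(n-1)^2}{8}+\epsilon}.
\]
If $n\geq6$ is even, then
\[
N^{\frac{n(n-2)}{8}}\ll_{n,T}\|\phi\|_\infty\ll_{n,T,\epsilon}N^{\frac{n(n-2)}{8}+\frac14+\epsilon},
\]
and the exponent on the right cannot be lowered.
\end{theorem}

For the probability measure, Rankin--Selberg theory gives $\|\phi\|_2^2=N^{o(1)}L(1,\pi,\mathrm{Ad})$. So for odd $n\geq7$ every newform satisfies
\[
\|\phi\|_\infty/\|\phi\|_2=N^{(n-1)^2/8+o(1)}L(1,\pi,\mathrm{Ad})^{-1/2}.
\]
The global lower bounds hold for all $n\geq3$. We do not obtain sharp global upper bounds for $n\leq5$, and for even $n$ we do not determine the size of each individual form.

Our starting point is to combine the local functional equation with Plancherel inversion. For $GL_2$ this is the basic identity of \cite{Sa}, and in higher rank the idea appears in \cite{JN}. We restrict $W_\pi$ to a block $GL_b$ and show, roughly, that its component at a tempered representation $\tau$ is
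\[
\gamma(\tfrac12,\pi\times\tau)^{-1}\int\gamma(1,\sigma\times\tau)\,\Phi_\sigma\,d\mu(\sigma),
\]
where $\sigma$ runs over the tempered dual of $GL_{n-1}$ and $\|\Phi_\sigma\|$ is essentially constant. Stationary phase is then replaced by a bound for the Plancherel measure of the pairs $(\sigma,\tau)$ whose conductor drops. Globally, we expand $\phi$ outwards from a position in the flag which is chosen according to the successive minima of two lattices.

\subsection{Notation and prerequisites}

Let $\OO$, $\p$, $\varpi$ have their usual meaning, and let $\psi$ be an unramified character of $F$. Write $G_r=GL_r(F)$ and $K_r=GL_r(\OO)$. Let $U_r$ be the upper unipotent subgroup and $\delta_r$ the modulus of the Borel subgroup. Groups of $\OO$-points have volume one. We embed $G_b$ in the upper left corner of $G_r$ and put $V_i=\langle e_1,\dots,e_i\rangle$. Log-conductors are denoted by $c(\cdot)$, and $\kappa=\lfloor\frac{n-1}2\rfloor$. Local implied constants depend only on $n$ and $\theta$.

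\textbf{Lattices.} For lattices $L\subset\Lambda$ put $K(L,\Lambda)=(1+\Hom(\Lambda,L))\cap GL(\Lambda)$. The new vector is fixed by $K_1(c)=K(\OO^{n-1}\oplus\p^c,\OO^n)$. To $g\in G_n$ we attach $(L,\Lambda)=g(\OO^{n-1}\oplus\p^c,\OO^n)$. Let $\ell_i$ and $\lambda_i$ be the volumes of the images of $L\cap V_i$ and $\Lambda\cap V_i$ in $V_i/V_{i-1}$, and put
\[
q^{d_i}=\lambda_i/\ell_i,\qquad q^{t_i}=\lambda_{i+1}/\ell_i.
\]
Then $d_i\geq0$ and $\sum d_i=c$. We call $(d,t)$ the \emph{type} of $g$. Using a basis of $\Lambda$ adapted to the flag, we find
\begin{equation}\label{eq:S}
S(g):=\vol(U_n\cap K(L,\Lambda))=\prod_{i<k}\ell_i/\lambda_k=q^{\sum w_id_i-\sum i(n-i)t_i}.
\end{equation}
The generic character is trivial on this group exactly when all $t_i\geq0$. Otherwise every $K_1(c)$-invariant Whittaker function vanishes at $g$. We put
\[
I(g)=[U_n\cap\OO^\times K(L,\Lambda):U_n\cap K(L,\Lambda)].
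\]
Unipotent elements act trivially on the graded pieces of $\Lambda/L$, so $I(g)\leq q^{c-d_i}$ for each $i$.

A \emph{cell} is the set of $g$ with given $(\ell_i,\lambda_i)_i$. Its $(U_n,K_1(c))$-double cosets correspond to $U_n(\OO)$-orbits of primitive covectors modulo $\p^c$, with at most $q^{d_i}$ choices for the $i$th coordinate. Hence in $U_n\backslash G_n$
\begin{equation}\label{eq:cell}
\vol(\text{cell of }g)\ll q^{-(n-1)c}S(g)^{-1}.
\end{equation}
The same notation is used in other ranks and levels. The duality $\widetilde W(g)=W(w_{\rm long}{}^tg^{-1})$ replaces $\pi$ by $\tilde\pi$ and $(L,\Lambda)$ by $(\Lambda^*,L^*)$, and it reverses $d$ and $t$.

We write $A\lp B$ for $A\ll(1+c+\sum t_i)^{O(1)}B$. Here $c$ is the largest level present and $t$ belongs to the cell under consideration, if there is one. We put
\[
\eta=\frac{1-2\theta}{8(1+c+\sum t_i)\log q},
\]
so that $q^{\eta(c+\sum t_i)}\asymp1$ and $(1-q^{-\eta})^{-1}\lp1$.

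\textbf{New vectors.} The norm $\|W\|^2=\int_{U_{n-1}\backslash G_{n-1}}|W|^2$ is $G_n$-invariant \cite{Be}. Write $L(s,\pi)=\prod_i(1-\xi_iq^{-s})^{-1}$. By \cite{Ma,Mi}, for $\nu\in\mathbb{Z}^{n-1}$ we have
\begin{equation}\label{eq:diag}
W_\pi(\varpi^\nu)=\delta_n^{1/2}(\varpi^\nu)s_\nu(\xi)
\end{equation}
if $\nu$ is a partition, and $W_\pi(\varpi^\nu)=0$ otherwise. Here $s_\nu$ is the Schur polynomial. In particular $\|W_\pi\|\asymp1$.

\textbf{The functional equation.} Throughout, $n=b+1+a$ with $b\geq1$, $a\geq0$, and $j=b+1$. For $X\in\Hom(F^n/V_j,V_b)$ put $u(X)=1+X$, and let $\bw=\left(\begin{smallmatrix}0&1_{a+1}\\1_b&0\end{smallmatrix}\right)$. For $h\in G_b$, and for $W'$ in the $\psi^{-1}$-Whittaker model of a tempered representation $\tau$ of $G_b$, define
\[
\mathcal TW(h)=\int W(\bw u(X)h)\,dX,\qquad Z(s,f,W')=\int_{U_b\backslash G_b}f(h)W'(h)|\det h|^{s-\frac{a+1}2}dh.
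\]
After a change of variables, \cite[Theorem 2.7]{JPSS} reads
\begin{equation}\label{eq:FE}
Z(s,\mathcal TW,W')=\pm\gamma(s,\pi\times\tau)Z(s,W,W'),
\end{equation}
and $Z(s,W,W')/L(s,\pi\times\tau)$ is a Laurent polynomial in $q^s$. Both integrals converge for $\theta<\Re s<1-\theta$. The function $X\mapsto W(\bw hu(X))$ is supported in a compact set depending only on the stabiliser of $W$ \cite[Lemma 2.6]{JPSS}. For real $s$,
\begin{equation}\label{eq:gamma}
|\gamma(s,\pi\times\tau)|=q^{(\frac12-s)c(\pi\times\tau)}\left|\frac{L(1-s,\tilde\pi\times\tilde\tau)}{L(s,\pi\times\tau)}\right|,
\end{equation}
and $c(\pi\times\tau)\ll c(\pi)+c(\tau)$ by \cite{BH}. We write $\|Z(s,f)\|_\tau$ for the norm of the functional $Z(s,f,\cdot)$.

\textbf{The Plancherel formula.} A smooth $f\in L^2(U_r\backslash G_r,\psi)$ decomposes over the tempered dual as $f=\int f_\sigma\,d\mu(\sigma)$, with $\|f\|^2=\int\|f_\sigma\|^2d\mu$. Here $\langle f_\sigma,W\rangle=\int f\overline W$ whenever this converges absolutely. Up to a factor $\asymp1$, $\mu$ is the Plancherel measure, whose density is the regularised adjoint $\gamma$-factor at $0$. See \cite[\S6.3]{SV} and \cite[\S\S2.13--2.14]{BP}.

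Let $\FF_r(D)$ be the set of tempered $\sigma$ with $c(\sigma)=D$. Let $\FF_r(D,\omega)$ be the subset where $\OO^\times$ acts by $\omega$. Let $\mathcal B(\sigma)$ be an orthonormal basis of $\sigma^{K_1(D)}$. Applying the formula to a function supported on one double coset gives
\begin{equation}\label{eq:Pl}
\int\sum_{W\in\mathcal B(\sigma)}|W(g)|^2d\mu\ll q^{rD}S(g),\qquad
\int_{\omega_\sigma|_{\OO^\times}=\omega}\sum_{W\in\mathcal B(\sigma)}|W(g)|^2d\mu\asymp q^{(r-1)D}I(g)S(g).
\end{equation}
The second relation holds if $\psi$ and $\omega$ agree on $U_r\cap\OO^\times K(L,\Lambda)$. Otherwise its left side is zero. Taking $g=1$ gives $\mu(\FF_r(D,\omega))\ll q^{(r-1)D}$.

\section{Calculating the spectral coefficients}

We begin with two estimates for vectors which need not be new.

\begin{lemma}\label{lm:old}
Let $\sigma$ be a tempered representation of $G_r$. The space $\sigma^{K_1(c(\sigma)+k)}$ has dimension at most $(1+k)^r$. Its unit vectors satisfy, for partitions $\nu$ with at most $r-1$ parts,
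\[
|W(\varpi^\nu)|\ll(1+k+|\nu|)^{O(1)}\delta_r^{1/2}(\varpi^\nu)q^{\frac12\sum\min(\nu_i,k)}.
\]
\end{lemma}
\begin{proof}
Let $\xi'$ be the parameters of $L(s,\sigma)$. By the theory of oldforms \cite{JPSS81,Re},
\[
\sum_\nu W(\varpi^\nu)\delta_{r-1}^{-1/2}(\varpi^\nu)s_\nu(x)=P(x)\prod_{i,l}(1-\xi'_lx_iq^{-1/2})^{-1},
\]
where $P$ is a symmetric polynomial of degree at most $k$ in each of $x_1,\dots,x_{r-1}$. This gives the dimension bound. The $s_\nu$ are orthonormal on the unitary group, where the product has size $\asymp1$. So the Schur coefficients of $P$ are $O(1)$. Expanding the product, the coefficient of $s_\nu$ is $\ll(1+k+|\nu|)^{O(1)}q^{-\frac12\sum(\nu_i-k)^+}$. Finally $\delta_{r-1}(\varpi^\nu)=\delta_r(\varpi^\nu)q^{|\nu|}$.
\end{proof}

The next lemma extends the $L^2$-argument behind \cite[Corollary 2.35]{Sa}.

\begin{lemma}\label{lm:mir}
Let $h\in G_b$ have type $(d,t)$ at level $E$. Put $Y=\sum_{i<b}(it_i+(b-i)d_i)$ and
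\[
\Delta_{k,\omega}(h)=\int_{\FF_b(E-k,\omega)}\sum_{W\in\mathcal B(\tau)}|W(h)|^2d\mu(\tau),
\]
where $\mathcal B(\tau)$ is taken at level $E$. Then
\[
\Delta_{k,\omega}(h)\lp q^{(b-1)(E-k)+Y}S(h),\qquad\sum_\omega\Delta_{k,\omega}(h)\lp q^{(b-1)(E-k)+Y+d_b}S(h).
\]
\end{lemma}
\begin{proof}
Let $P$ be the mirabolic subgroup and $K=K(L,\Lambda)$. The group $P\cap K$ consists of the units in $1+\Hom(\Lambda,L\cap V_{b-1})$, so it has volume $\asymp q^{-Y}$. Restricting the integral $\int_{U_b\backslash P}|W(ph)|^2dp=\|W\|^2$ to this group gives
\begin{equation}\label{eq:mir}
|W(h)|^2\ll q^YS(h)\|W\|^2.
\end{equation}
This proves the first bound.

Every unit congruent to $1$ modulo $\p^{d_b}$ is the scalar by which some element of $P\cap\OO^\times K$ acts on $\Lambda/L$; such elements are written down in Lemma~\ref{lm:scale}. Using $\OO^\times K$ in place of $K$ therefore multiplies \eqref{eq:mir} by $O(I(h)q^{d_b-E})$. At most $q^E/I(h)$ characters $\omega$ are compatible with $\psi$, and the second bound follows.
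\end{proof}

We now decompose a unipotent translate of the new vector. Such translates are known to be test vectors; compare \cite{BKL} and Nelson's contribution to \cite{FP}.

\begin{lemma}\label{lm:flat}
Let $r=n-1$, $y=\varpi^{-D}e_r$ and $W^D_\pi=\pi\left(\begin{smallmatrix}1_r&y\\0&1\end{smallmatrix}\right)W_\pi$. For $\sigma\in\FF_r(D-k)$ we have
\[
\|Z(\tfrac12,W^D_\pi)\|_\sigma^2\lp q^{-rD+\kappa k}.
\]
If $\pi$ is tempered and $k=0$, then $\|Z(s,W^D_\pi)\|^2_\sigma\gg q^{-rD}$ for $\frac12\leq s\leq1$.
\end{lemma}
\begin{proof}
We may take the unit vector $W'\in\sigma$ to be fixed by the stabiliser in $K_r$ of $y$ modulo $\OO^r$. This stabiliser is conjugate to $K_1(D)$. By \eqref{eq:diag},
\[
Z(s,W_\pi^D,W')=\sum_\nu s_\nu(\xi)q^{-|\nu|s}\delta_r^{-1/2}(\varpi^\nu)W'_{\nu_r}(\varpi^\nu),\qquad
W'_m=\int_{K_r}\psi(\varpi^me_r^*gy)\sigma(g)W'dg.
\]
The vector $W'_m$ is fixed by $K_1(l)$, where $l=(D-m)^+$. It is the value at $e_r^*$ of the Fourier transform of a $K_r$-equivariant function on the primitive vectors of $(\OO/\p^l)^r$. This transform has the same norm at all primitive covectors, so Parseval's identity gives $\|W'_m\|^2\ll q^{-rl}$.

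By Lemma~\ref{lm:old}, the term indexed by $\nu$ at $s=\frac12$ is
\[
\ll(1+k+|\nu|)^{O(1)}q^{-rD/2}|s_\nu(\xi)|q^{-\frac12\sum(\nu_i-k)^+}.
\]
The factor $L(s,\pi)$ has degree less than $n$, and by unitarity each $\xi_i$ outside the unit circle is paired with one inside. So there are at most $\kappa$ of them, and $|s_\nu(\xi)|\ll(1+|\nu|)^{O(1)}q^{\theta(\nu_1+\dots+\nu_\kappa)}$. Summing over $\nu$ gives the upper bound.

If $k=0<D$, then $W'_m=0$ for $m>0$. The Fourier transform is then supported on primitive covectors, so $W'_0$ is a new vector with $\|W'_0\|^2\asymp q^{-rD}$. Cauchy's identity gives $|Z|\asymp q^{-rD/2}\prod_{i,l}|1-\xi_i\xi'_lq^{-s}|^{-1}$. The same formula holds for $D=0$.
\end{proof}

\section{The shape of Whittaker new vectors on block diagonal matrices}

Fix $(b,j,a)$. For $g$ of type $(d,t)$ put $E=\sum_{i<j}d_i$, $D=\sum_{i>j}d_i$ and
\[
Y^-=\sum_{i<j}\big(it_i+(j-i)d_i\big),\qquad Y^+=\sum_{j\leq i<n}(n-i)t_i+\sum_{i>j}(i-j)d_i.
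\]
Let $S^-$, $S^\circ$ and $S^+$ be the parts of the product \eqref{eq:S} with $i<k<j$, with $i<j<k$, and with $j<i<k$. Then
\begin{equation}\label{eq:split}
S=S^-S^\circ S^+q^{bE+aD-Y^--Y^+}.
\end{equation}

Choose $k_{E,D}\in K_n$ such that the last row of its inverse is
\[
x=\varpi^{c-E}e_b^*+\varpi^De_j^*+e_{j+1}^*,
\]
the last term being omitted if $a=0$. Its lattices are $\Lambda=\OO^n$ and $L=\{y\in\OO^n:xy\in\p^c\}$. The integral points of the parabolic subgroup of type $(b,1,a)$ carry every primitive covector modulo $\p^c$ to one of this form. By the Iwasawa decomposition it is therefore enough to study
\[
W(h,h')=W_\pi(\diag(h,1,h')k_{E,D}),\qquad h\in G_b,\ h'\in G_a.
\]
This function is $K_1(E)$-invariant in $h$, and the $\ell_i,\lambda_i$ with $i\leq b$ are those of $h$ at level $E$.

If $a=0$ we write $W(h)$. In this case the dual lattices are those of $\diag(1_b,\varpi^{-c})\left(\begin{smallmatrix}1_b&\varpi^{-E}e_b\\0&1\end{smallmatrix}\right)$. Since the new vector is unique, \eqref{eq:FE} gives, for real $s$,
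\begin{equation}\label{eq:a0}
\|Z(s,W)\|_\tau=q^{bc(\frac12-s)}|\gamma(s,\pi\times\tau)|^{-1}\|Z(1-s,W_{\tilde\pi}^E)\|_{\tilde\tau}.
\end{equation}

\begin{lemma}\label{lm:scale}
For units $\zeta\equiv1\bmod\p^{c-E}$ we have
\[
W(h,h')=\omega_\pi(\zeta)^{-1}\psi\big(\varpi^{-d_j}h_{bb}(\zeta-1)\big)W(\zeta h,h').
\]
\end{lemma}
\begin{proof}
Put $B=\varpi^{E-c}(\zeta-1)e_b\otimes(\varpi^De_j^*+e_{j+1}^*)$ and $g=\left(\begin{smallmatrix}\zeta1_b&B\\0&1_{a+1}\end{smallmatrix}\right)\in K_n$. Then $xg=\zeta x$, so $g$ acts on $\pi(k_{E,D})W_\pi$ by $\omega_\pi(\zeta)$. Now move the unipotent part of $g$ to the left.
\end{proof}

Suppose that $a\geq1$. Identify $H=\langle e_i:i\neq j\rangle$ with $F^{n-1}$, and let $\bw_0$ be the permutation which moves $e_j$ to the first place. Define
\[
z=1+e_j\otimes(\varpi^{d_j}e_b^*+\varpi^{-D}e_{j+1}^*),\qquad\Phi(y)=W_\pi(\bw_0\,y\,z\,k_{E,D})\quad(y\in GL(H)).
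\]
With $M=\{y\in H\cap\OO^n:y_{j+1}\in\p^D\}$ we have
\[
zL=M\oplus\p^{c-D}e_j,\qquad z\Lambda=M\oplus\OO(\varpi^{-D}e_j+e_{j+1}).
\]
So $\Phi$ is invariant under $K(M,H\cap\OO^n)$, a conjugate of $K_1(D)$ which contains $K_b$. Moreover, once $e_j$ is moved to the last place, these are the lattices of a $G_{n-1}$-translate of $W_\pi^D$, up to a scalar. Hence \eqref{eq:FE} for $G_n\times G_{n-1}$ and Lemma~\ref{lm:flat} give
\begin{equation}\label{eq:Phi}
\|\Phi_\sigma\|^2\lp q^{-(n-1)D+\kappa(D-c(\sigma))},\qquad\Phi_\sigma=0\ \text{ if }c(\sigma)>D.
\end{equation}

\begin{lemma}\label{lm:rep}
Let $a\geq1$ and $W'\in\tau^{K_1(E)}$. Then
\begin{multline*}
\gamma(\tfrac12-\eta,\pi\times\tau)Z(\tfrac12-\eta,W(\cdot,h'),W')=C(\tau)C'(h')\,q^{bd_j(\frac a2+\eta)}\int\gamma(1-\eta,\sigma\times\tau)\\
\times\int_{U_{b-1}\backslash G_{b-1}}\Phi_\sigma\big(\diag(\varpi^{d_j}p,\varpi^{d_j},h')\big)W'(p)|\det p|^{-\frac a2-\eta}\,dp\,d\mu(\sigma),
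\end{multline*}
where $|C(\tau)|\asymp1$ and $|C'(h')|=1$.
\end{lemma}
\begin{proof}
Let $\bw'$, $\mathcal T'$ and $Z'$ refer to the pair $G_{n-1}\times G_b$, so that $\bw=\bw_0\bw'$. In the integral defining $\mathcal T$ we insert $z^{-1}z$ and move $z^{-1}$ to the left. This gives
\begin{equation}\label{eq:T}
\mathcal T\big(W(\cdot,h')\big)(h)=C'(h')\int\psi(\varpi^{d_j}v_b)\,\Phi\big(\bw'u(X)\diag(h,h')\big)\,dX,\qquad v=h^{-1}Xe_{j+1}.
\end{equation}
By smoothness, $\Phi(y)\neq0$ confines the first column of $y^{-1}$ to a fixed lattice. Here this column is $h'^{-1}e_{j+1}-v$. So $v$ may be restricted to any sufficiently large lattice $\Omega\subset V_b$. Put
\[
\Phi^\sharp(y)=\int_\Omega\psi(\varpi^{d_j}v_b)\,\Phi\big(y(1+v\otimes e_{j+1}^*)\diag(1,h')\big)\,dv.
\]
The integral in \eqref{eq:T} equals $|\det h|\,\mathcal T'\Phi^\sharp(h)$. Its zeta integral at $\frac12-\eta$ is $Z'(1-\eta,\mathcal T'\Phi^\sharp,W')$.

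We insert the spectral decomposition of $\Phi$. The integrals may be interchanged: the integral in $\mathcal T'$ runs over a fixed compact set, Cauchy--Schwarz and the Plancherel formula give $\int|\Phi_\sigma|\,d\mu\ll_\Phi\delta_{n-1}^{1/2}$, and $1-\eta<1$. Applying \eqref{eq:FE} to each $\sigma\times\tau$, we obtain
\[
\pm\int\gamma(1-\eta,\sigma\times\tau)Z'(1-\eta,\Phi_\sigma^\sharp,W')\,d\mu(\sigma).
\]
Finally,
\[
\Phi_\sigma^\sharp(h)=\Phi_\sigma(\diag(h,h'))\int_\Omega\psi\big((e_b^*h+\varpi^{d_j}e_b^*)v\big)\,dv.
\]
Fourier inversion in the last row of $h$ restricts the zeta integral to $h=-\varpi^{d_j}\diag(p,1)$, with measure a constant $\asymp1$ times $|\det h|^{-1}dp$. This is the stated formula.
\end{proof}

At the edge of the support we can do better than an estimate.

\begin{lemma}\label{lm:lower}
Let $D=0$ and $h'=\varpi^{c-E}1_a$.
\begin{enumerate}
\item If $E=0$, then $|W(1,h')|=q^{abc/2}$.
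\item Let $n=2b$, $E=\lfloor c/2\rfloor\geq1$, $c(\omega_\pi)=c$ and $q>2$. Then $|W(h,h')|^2\gg q^{cw+E}$ for some $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
The conditions $t_i\geq0$ show that $W(h,h')$ is supported on $|\det h|\leq q^{bE}$. They also show that the $K_{n-1}$-invariant function $\Phi$ is supported on $|\det y|\geq q^{-(n-1)c}$, with equality only on $\varpi^cU_{n-1}K_{n-1}$. So \eqref{eq:T} is supported on $|\det h|\geq q^{-bc-aE}$.

Suppose that $c(\pi\times\tau)=bc+(n-1)E$. Divide the two zeta integrals in \eqref{eq:FE} by their $L$-factors. The $\epsilon$-factor moves the extreme term of one Laurent polynomial to the extreme term of the other. Thus
\begin{equation}\label{eq:lead}
q^{\frac a2(bc+aE)}\int_{|\det h|=q^{-bc-aE}}\mathcal TW\cdot W'=\pm\epsilon(\tfrac12,\pi\times\tau)\,q^{-\frac a2bE}\int_{|\det h|=q^{bE}}W\cdot W'.
\end{equation}

For (1), take $W'$ spherical. On the right only $h\in U_bK_b$ contributes. On the left only $h\in\varpi^cU_bK_b$ contributes, and for $h=\varpi^c$ the matrix $X$ in \eqref{eq:T} must be integral. Hence $|W(1,h')|=q^{abc/2}|\Phi(\varpi^c)|$. The same argument with $a=0$, where $\mathcal TW=\Phi$, gives $|\Phi(\varpi^c)|=1$.

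For (2), let $\omega=\omega_\pi|_{\OO^\times}$ and $h=v\varpi^{-E}1_b$ with $v\in\OO^\times$. By Lemma~\ref{lm:scale}, $W(h,h')$ vanishes unless $v$ lies in one class modulo $\p^E$, which is determined by $\omega$. Choose $v$ in this class. Then $W(h,h')$ is $[\OO^\times:1+\p^E]$ times its component under any fixed character of $\OO^\times$ of log-conductor $E$. Such a character exists because $q>2$.

A generic representation with the same conductor as its central character is the sum of one character and an unramified representation. This applies to $\pi$ and to every $\tau$ occurring in our component. So $c(\pi\times\tau)=bc+(n-1)E$. If $\pi$ varies with $c$ and $\omega$ fixed, then $\epsilon(\frac12,\pi\times\tau)$ and the left side of \eqref{eq:lead} change by factors of modulus one which do not depend on $\tau$. Hence $|W(h,h')|$ is the same for all such $\pi$. By \eqref{eq:Pl}, its square is $\gg IS=q^{E+cw}$.
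\end{proof}

\section{Estimation of Plancherel integrals}

The factor $\gamma(1-\eta,\sigma\times\tau)$ in Lemma~\ref{lm:rep} is large when $c(\sigma\times\tau)$ is small. We show that this is rare.

\begin{lemma}\label{lm:drop}
For $1\leq r,s\leq n$ and all $D$, $E$ and $\omega$ we have
\[
\int_{\FF_r(D)}\int_{\FF_s(E,\omega)}q^{-c(\sigma\times\tau)}\,d\mu(\tau)\,d\mu(\sigma)\lp q^{(r-s)(D-E)-E+2\min(D,E)}.
\]
\end{lemma}
\begin{proof}
We prove this for $E\geq D$, together with the bound $q^{(r-s)(D-E)+D}$ for the same integral over all of $\FF_s(E)$. The case $E<D$ follows from the latter bound by dropping the condition on $\omega$ and exchanging the two factors. We may assume that $E\geq1$.

\textbf{Case I: $s=r+1$.} Let $W_\tau(h)=W_\tau(hk_{D,0})$ be the function in \eqref{eq:a0}, formed with $(\tau,E,D)$ in place of $(\pi,c,E)$. By \eqref{eq:a0}, \eqref{eq:gamma} and Lemma~\ref{lm:flat},
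\[
\|Z(\eta,W_\tau)\|_\sigma^2\gg q^{r(E-D)-c(\sigma\times\tau)}\qquad\text{for }\sigma\in\FF_r(D).
\]
The Plancherel formula on $G_r$ gives
\[
q^{r(E-D)}\int_{\FF_r(D)}q^{-c(\sigma\times\tau)}d\mu(\sigma)\ll\int_{U_r\backslash G_r}|W_\tau(h)|^2|\det h|^{2\eta-1}dh.
\]
We integrate over $\tau$ using \eqref{eq:Pl} on $G_{r+1}$. We have $S(hk_{D,0})=S(h)|\det h|q^{-D}$. So, by \eqref{eq:cell}, each cell contributes $\ll q^{(r+1)E-rD}|\det h|^{2\eta}$. Since $|\det h|=q^{(r+1)D-Y^-}$, the sum of $|\det h|^{2\eta}$ over the cells is $\lp1$. This gives the required bound $q^E$. If $\omega$ is fixed, we gain the factor $I(hk_{D,0})q^{-E}\leq q^{D-E}$, again as required.

\textbf{Case II: general $r$ and $s$.} Let $\chi$ run over the unramified unitary characters, with probability measure $d\chi$. The formula for the Plancherel density gives
\[
d\mu(\sigma\boxplus\chi)\asymp|\gamma(0,\sigma\otimes\chi^{-1})|^2d\mu(\sigma)d\chi\asymp q^D|L(0,\sigma\otimes\chi^{-1})|^{-2}d\mu(\sigma)d\chi.
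\]
The reciprocal of the $L$-factor is a polynomial with constant term $1$, so its mean square is at least $1$. Also $c((\sigma\boxplus\chi)\times\tau)=c(\sigma\times\tau)+E$. Hence the integral for $(r+1,s)$ is $\gg q^{D-E}$ times that for $(r,s)$. In the same way the integral for $(r,s+1)$ is $\gg q^{E-D}$ times that for $(r,s)$. This reduces the claim to Case I.
\end{proof}

Put $f^{h'}(h)=W(h,h')|\det h|^{-a/2-\eta}$, omitting $\eta$ if $a=0$. This function is square-integrable because $\eta<\frac12-\theta$. Let $f^{h'}_{k,\omega}$ be its projection to $\FF_b(E-k,\omega)$.

\begin{lemma}\label{lm:spec}
Let $S^\circ$ and $S^+$ be evaluated at $\diag(1,1,h')k_{E,D}$.
\begin{enumerate}
\item If $a\geq\kappa-2$, then $\|f^{h'}_{k,\omega}\|^2\lp S^\circ S^+q^{(a+2)D-E+(a+1)k}$.
\item If $a>\kappa$, then $\int_{\OO^\times}\sum_\omega\|f^{\zeta h'}_{k,\omega}\|^2d\zeta\lp S^\circ S^+q^{(a-1)D+ak+2(E-k)}$.
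\end{enumerate}
\end{lemma}
\begin{proof}
If $a=0$, then \eqref{eq:a0} and Lemma~\ref{lm:flat} give the bound $q^{(b-1)(E-k)-bE+\kappa k}\leq q^{-E}$. Now let $a\geq1$, and put
\[
R(\sigma)=q^{abd_j-(n-1)D}\sum_W\int_{U_{b-1}\backslash G_{b-1}}\big|W\big(\diag(\varpi^{d_j}p,\varpi^{d_j},h')\big)\big|^2|\det p|^{-a-2\eta}dp,
\]
where $W$ runs over an orthonormal basis of the $K(M,H\cap\OO^n)$-fixed vectors of $\sigma$. Only $p\in U_{b-1}\varpi^\nu K_{b-1}$ with $\nu$ a partition contributes. At the point in question, the quantity \eqref{eq:S} for $G_{n-1}$ is
\[
\delta_{b-1}(p)|\det p|^{a+1}q^{-abd_j}\cdot q^{aE}S^\circ S^+.
\]
So \eqref{eq:Pl} gives
\[
\int R\,d\mu\ll q^{aE}S^\circ S^+\sum_\nu q^{-(1-2\eta)|\nu|}\ll q^{aE}S^\circ S^+.
\]

By \eqref{eq:gamma} we have $|\gamma(\frac12-\eta,\pi\times\tau)|\asymp1$ and $|\gamma(1-\eta,\sigma\times\tau)|^2\lp q^{-c(\sigma\times\tau)}$. Apply Cauchy--Schwarz in Lemma~\ref{lm:rep}, first in $p$ and then in $\sigma$, and use \eqref{eq:Phi}. We obtain
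\begin{equation}\label{eq:CS}
\|Z(\tfrac12-\eta,W(\cdot,h'))\|_\tau^2\lp\int R\,d\mu\cdot\sum_{l=0}^Dq^{\kappa l}\int_{\FF_{n-1}(D-l)}q^{-c(\sigma\times\tau)}d\mu(\sigma).
\end{equation}
After integration over $\tau$, Lemma~\ref{lm:drop} bounds the $l$th summand by
\[
q^{\kappa l+(a+2)(D-l)-(a+1)(E-k)}.
\]
This proves (1).

Since $\Phi$ is $K_b$-invariant, replacing $h'$ by $\zeta h'$ multiplies the inner integral in Lemma~\ref{lm:rep} by $\omega_\sigma(\zeta)$. So the contributions of different $\omega_\sigma|_{\OO^\times}$ are orthogonal as functions of $\zeta$. We apply \eqref{eq:CS} to each of them, with both $\sigma$-integrals restricted accordingly, and integrate over all of $\FF_b(E-k)$. Lemma~\ref{lm:drop}, now with the central character of $\sigma$ fixed, bounds the $l$th summand by
\[
q^{\kappa l+(a-1)(D-l)-(a-2)(E-k)}.
\]
The restricted integrals of $R$ add up to $\int R\,d\mu$, and (2) follows.
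\end{proof}

\section{The size of Whittaker new vectors}

\begin{lemma}\label{lm:point}
Let $b=\lfloor n/2\rfloor+1$. For $g$ of type $(d,t)$ we have $|W_\pi(g)|^2\lp S(g)q^{\mathcal E}$, where
\[
\mathcal E=\sum_{r\geq1}(2r-1)d_{b-r}+d_{b+1}+\sum_{r\geq2}(r+2)d_{b+r}+\sum_{i<b}2it_i+bt_b+\sum_{i>b}(n-i)t_i.
\]
\end{lemma}
\begin{proof}
Here $a=\kappa-1$ and $a+1\leq b-1$. Averaging Lemma~\ref{lm:scale} over $\zeta$ gives
\[
f^{h'}(h)=\sum_{k,\omega}G(\omega)f^{h'}_{k,\omega}(h).
\]
The $G(\omega)$ are Fourier coefficients of a function of modulus one on the units congruent to $1$ modulo $\p^{c-E}$. Each character of this group has at most $q^{c-E}$ extensions to $\OO^\times$. So $\sum_\omega|G(\omega)|^2\leq q^{c-E}=q^{d_j+D}$.

We also have $|f^{h'}_{k,\omega}(h)|^2\leq\|f^{h'}_{k,\omega}\|^2\Delta_{k,\omega}(h)$. Cauchy--Schwarz in $\omega$, Lemma~\ref{lm:spec}(1) and the second bound of Lemma~\ref{lm:mir} now give
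\[
|W(h,h')|^2\lp S^-S^\circ S^+\max_k q^{d_j+D}\,q^{(a+2)D-E+(a+1)k}\,q^{(b-1)(E-k)+Y+d_b}.
\]
Here $S^\circ$ is evaluated at $(h,h')$, which absorbs the factor $|\det h|^a$. The maximum is attained at $k=0$, and $Y=Y^--E-bt_b$. By \eqref{eq:split} the right side is $S(g)$ times $q$ to the power
\[
2Y^-+Y^++d_j+3D-3E+d_b-bt_b=\mathcal E.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
The lower bounds are contained in Lemma~\ref{lm:lower}, since $ab=w$ for $b=\lfloor n/2\rfloor$.

The inequality \eqref{eq:mir} holds for $\pi$ and for $\tilde\pi$. The geometric mean of the two is $|W_\pi(g)|^2\ll q^{O(c)-\frac12\sum t_i}$, so we may assume that $\sum t_i\ll c$. The coefficient of $t_i$ in $\mathcal E$ is at most $i(n-i)$. By \eqref{eq:S} we may therefore discard the $t_i$.

\textbf{Case I: $n$ is odd.} Then $w_{b\pm r}=w-r^2$, and the coefficient of $d_{b\pm r}$ in $\mathcal E$ is at most $r^2$. Hence $|W_\pi(g)|^2\lp q^{cw}$.

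\textbf{Case II: $n=2m$.} Then $w_{b-r}=w-r(r-1)$ and $w_{b+r}=w-r(r+1)$. Lemma~\ref{lm:point} and its dual bound $q^{-cw}|W_\pi(g)|^2$ by $q$ to either of the powers
\[
d_m+d_{m-1}-d_{m+2},\qquad d_{m+1}+d_{m+2}-d_{m-1}.
\]
These are integers with sum at most $c$, so one of them is at most $\lfloor c/2\rfloor$.
\end{proof}

For the global problem we also need a mean square bound.

\begin{lemma}\label{lm:mass}
Let $1\leq b<a$ and $g\in G_n$. Let $\mathbf h=\diag(h,1,h')$ run over the elements of $(U_b\backslash G_b)\times(U_a\backslash G_a)$ for which $\mathbf hg$ has a given type. Then
\[
\int|W_\pi(\mathbf hg)|^2S^\circ(\mathbf hg)^{-1}d\mathbf h\lp q^{(a-b)E+Y^-}.
\]
\end{lemma}
\begin{proof}
We may take $g=k_{E,D}$. Then $h$ and $h'$ run over cells $\mathcal C$ and $\mathcal C'$, both stable under $\OO^\times$. On $\mathcal C$ the components with different $\omega$ are orthogonal. By \eqref{eq:cell} and the first bound of Lemma~\ref{lm:mir},
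\[
\int_{\mathcal C}|f^{h'}|^2\lp\sum_{k,\omega}\|f^{h'}_{k,\omega}\|^2\int_{\mathcal C}\Delta_{k,\omega}\lp\sum_kq^{Y-(b-1)k}\sum_\omega\|f^{h'}_{k,\omega}\|^2.
\]
We integrate over $\mathcal C'$, which has volume $\ll q^{-(a-1)D}/S^+$. Since $a>\kappa$, Lemma~\ref{lm:spec}(2) gives the bound $\max_{k\leq E}q^{Y+(a-b+1)k+2(E-k)}$. Finally, $a-b+1\geq2$ and $Y\leq Y^--E$.
\end{proof}

\section{The size of newforms}

From now on $\pi$ is the cuspidal representation of Theorem~\ref{th:global}, and $W=W_\infty\prod_pW_{\pi_p}$. Implied constants may depend on $n$, $T$ and a small $\epsilon>0$, and we may assume that $N$ is large. By \cite{LRS,MS} we can take $\theta=\frac12-\frac1{n^2+1}$ at all places. Integrating $\phi$ over $U_n(\Q)\backslash U_n(\A)$ gives $\|\phi\|_\infty\geq\sup|W|$. So the lower bounds follow from Theorem~\ref{th:local}.

Put $u_i=\min(i,n-i)$, and let $y_i$ be the simple roots in the Iwasawa decomposition at infinity. We use the standard estimate
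\begin{equation}\label{eq:arch}
|W_\infty|\ll_A\prod_iy_i^{\frac12(i(n-i)-u_i)}(1+y_i)^{-A}.
\end{equation}
It can be read off from Givental's integral \cite{GKLO}, because any $i$ of the spectral parameters have a sum with real part at most $\theta u_i$.

For integers $m_1,\dots,m_{n-1}$ coprime to $N$, let $A(m)=\prod_ps_\nu(\xi_p)$ with $\nu_i-\nu_{i+1}=v_p(m_i)$ and $\nu_n=0$. For each $b$,
\begin{equation}\label{eq:RS}
\sum_m|A(m)|^2\prod_{i\leq b}m_i^{-i(1+\epsilon)}\prod_{i>b}m_i^{-(n-i)(1+\epsilon)}\ll N^\epsilon.
\end{equation}
To see this, use the identity \cite{Ko}
\[
\sum_{\nu,\nu'}s_{(\nu,0,-\nu')}(\xi)s_\nu(x)s_{\nu'}(x')=\frac{\prod(1-x_ix'_k)}{\prod(1-\xi_lx_i)\prod(1-\xi_l^{-1}x'_k)}\qquad(x\in\mathbb C^b,\ x'\in\mathbb C^a).
\]
Parseval's identity on $|x_i|=|x'_k|=p^{-(1+\epsilon)/2}$ bounds the Euler factor of \eqref{eq:RS} by $(1+p^{-1-\epsilon})^{2ab}L(1+\epsilon,\pi_p\times\tilde\pi_p)^2$. Then apply Li's bound $L(1+\epsilon,\pi\times\tilde\pi)\ll N^{o(1)}$ \cite{Li}.

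\subsection{Successive minima}

An element $g\in GL_n(\A)$ defines lattices $L\subset\Lambda\subset\Q^n$ with $\Lambda/L$ cyclic of order $N$. It also defines the Euclidean norm $|g_\infty^{-1}\cdot|$. Let $\alpha_i$ and $\beta_i$ be the successive minima of $L$ and of $\Lambda$, and put
\[
x_i=\log_N\frac{\alpha_i}{\beta_i}\geq0,\qquad z_i=\log_N\frac{\alpha_i}{\beta_{i+1}},\qquad\Sigma(g)=\prod_{i<k}\Big(1+\frac{\beta_k}{\alpha_i}\Big).
\]
By Minkowski's theorem $\sum x_i=1+o(1)$. Using reduced bases, we see that $\Hom(\Lambda,L)$ has $O(\Sigma(g))$ elements of bounded norm. We call $j\in\{2,\dots,n-1\}$ a \emph{gap} if $\beta_{j+1}>N^\epsilon\alpha_{j-1}$, that is, if $x_j>z_{j-1}+z_j+\epsilon$.

Suppose that $j$ is a gap or $j=n$. The span of the first $b$ minima of $L$ then lies in the span of the first $j$ minima of $\Lambda$. After translating $g$ by $GL_n(\Q)$, we assume that these spans are $V_b$ and $V_j$. Put
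\[
\phi_j(g)=\sum_{\gamma\in U_b(\Q)\backslash GL_b(\Q)}\ \sum_{\gamma'\in U_a(\Q)\backslash GL_a(\Q)}W(\diag(\gamma,1,\gamma')g).
\]
Thus $\phi_n=\phi$.

\begin{lemma}\label{lm:gap}
We have $\phi(g)\ll1$ unless $z_i\geq-\epsilon$ for all $i$. If these inequalities hold and $j$ is a gap, then $\phi(g)=\phi_j(g)+O(1)$.
\end{lemma}
\begin{proof}
The form $\phi$ is reproduced by a smooth kernel at infinity with bounded support and bounded derivatives. The local mean value inequality therefore bounds each derivative of $\phi$ near $g$ by $N^{O(1)}\Sigma(g)^{1/2}$. Here $\Sigma(g)$ accounts for the elements of $GL_n(\Q)$ which identify points of the neighbourhood.

Let $V\subset V'$ be rational subspaces such that $\Hom(\Lambda/(\Lambda\cap V'),L\cap V)$ has a basis of norm $O(1/\rho)$, with $\rho\geq1$. The function $X\mapsto\phi((1+X)_\infty g)$ is periodic under this lattice. Integration by parts shows that it differs from its mean by $O_A(\rho^{-A}N^{O(1)}\Sigma(g)^{1/2})$.

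Suppose that $\rho=\max_i\beta_{i+1}/\alpha_i$ exceeds $N^\epsilon$. Then $\Sigma(g)\ll(\rho N)^{O(1)}$. For the maximising $i$, the first $i$ minima of $L$ and of $\Lambda$ span the same space. Take this space as $V=V'$. The mean vanishes by cuspidality, which proves the first claim.

For a gap, take $V=V_b$, $V'=V_j$ and $\rho=N^\epsilon$. The mean is the constant term of $\phi$ along $\{u(X)\}$. Let $R$ be the group of block upper triangular matrices of type $(b,1,a)$ with middle entry $1$, modulo $\{u(X)\}$. It is the product of mirabolic subgroups of $GL(V_j)$ and $GL(\Q^n/V_b)$, and the constant term is cuspidal on both factors. The usual Whittaker expansion on each factor shows that it equals $\phi_j$.
\end{proof}

We assume from now on that all $z_i\geq-\epsilon$. Then all ratios of successive minima are $N^{O(1)}$. Write $L/V_b$ for the image of $L$ in $\Q^n/V_b$, and similarly for $\Lambda$. Define
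\[
\Xi^-=\frac{\covol(L\cap V_b)^{b+1}}{\covol(\Lambda\cap V_j)^b},\qquad\Xi^+=\frac{\covol(L/V_b)^a}{\covol(\Lambda/V_j)^{a+1}}.
\]
By the product formula,
\begin{equation}\label{eq:prod}
\Xi^-=\prod_pp^{Y_p^-}\prod_{i<j}y_i^{-i},\qquad\Xi^+=\prod_pp^{Y_p^+}\prod_{i\geq j}y_i^{-(n-i)}.
\end{equation}
By Minkowski's theorem, $\log_N\Xi^\pm$ is given up to $o(1)$ by the formula for $Y^\pm$, with $(x,z)$ in place of $(d,t)$.

\subsection{Two estimates}

\begin{lemma}\label{lm:centre}
If $n$ is odd and $j=\frac{n+1}2$ is a gap, then $\phi_j(g)\ll N^{w/2+O(\epsilon)}$.
\end{lemma}
\begin{proof}
Here $a=b=\kappa$. Up to signs, a term of $\phi_j(g)$ is determined by a rational flag through $V_b$ and $V_j$, together with the integers $m_i=\prod_pp^{t_{i,p}}$. Let $A_i\geq B_i$ be the covolumes of the graded pieces of $L$ and $\Lambda$ for this flag, and put $s_i=A_i/B_{i+1}$. Then $y_i=m_i/s_i$, and $\prod s_i^{u_i}\leq\Xi^-\Xi^+\ll N^{O(1)}$.

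Fix the $d_{i,p}$, for which there are $O(N^\epsilon)$ choices. Fix also the $m_i$ and dyadic ranges for the $y_i$. This determines all $A_i$ and $B_i$ up to constants. We count the flags by moving outwards from the middle. For $k>j$, the $k$th step is the choice of a primitive vector of length $\asymp B_k$ in a quotient of $\Lambda$. If the flag can be completed, this quotient has a filtration with covolumes $\asymp B_k,\dots,B_n$. So there are
\[
\ll\prod_{l>k}(1+B_k/B_l)\ll\prod_{l>k}\prod_{k\leq i<l}(1+s_i)
\]
choices. The steps with $k<j$ are dual, with $L$ in place of $\Lambda$. Altogether there are $\ll\prod_i(1+s_i)^{u_i(\kappa-u_i)}$ flags. Note that $1+s_i\leq s_i(1+y_i)$.

Write $m_i=m_i'm_i''$ with $m_i'\mid N^\infty$ and $(m_i'',N)=1$. The coefficient of $t_i$ in Lemma~\ref{lm:point} is at most $2u_i$. Together with \eqref{eq:arch}, this bounds each term by
\[
N^{w/2+\epsilon}|A(m'')|\prod_is_i^{-\frac12u_i(n-u_i)}(m_i')^{u_i+\epsilon}y_i^{-u_i/2}(1+y_i)^{-A}.
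\]
We multiply by the number of flags, which changes the exponent of $s_i$ to $-\frac12u_i(u_i+1)$. We also multiply by $N^{O(\epsilon)}\prod s_i^{-2\epsilon u_i}\gg1$. The result is
\[
N^{w/2+O(\epsilon)}|A(m'')|\prod_i(m_i'')^{-\frac12u_i(u_i+1)-2\epsilon u_i}(m_i')^{-\epsilon}\,y_i^{\epsilon}(1+y_i)^{-1}
\]
at most. The sums over $m'$ and over the dyadic ranges are $O(N^\epsilon)$. By Cauchy--Schwarz, \eqref{eq:RS} and the convergence of $\sum_mm^{-u_i^2-\epsilon}$, so is the sum over $m''$.
\end{proof}

\begin{lemma}\label{lm:L2}
If $j$ is a gap with $b<a$, and $N_1=[\Lambda\cap V_b:L\cap V_b]$, then
\[
|\phi_j(g)|^2\ll N^{O(\epsilon)}\Sigma(g)(\Xi^-)^2\,\Xi^+N_1^{a-b}.
\]
For $j=n$ we have $|\phi(g)|^2\ll N^{O(\epsilon)}\Sigma(g)\Xi^-$.
\end{lemma}
\begin{proof}
Let $R$ be as in the proof of Lemma~\ref{lm:gap}. Let $\Omega\subset R(\A)$ be the product of a small ball at infinity, for the norm defined by $g$, with the unit groups of
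\[
1+\Hom(\Lambda\cap V_j,L\cap V_b)\quad\text{and}\quad1+\Hom(\Lambda/V_j,L/V_b)
\]
at the finite places. These groups lift to $K(L,\Lambda)$, so they fix $r\mapsto\phi_j(rg)$. We have $\vol(\Omega)\gg(\Xi^-\Xi^+)^{-1}$. The number of rational points of $\Omega\Omega^{-1}$ is $\ll\Sigma(g)/\Sigma^\circ$, where $\Sigma^\circ=\prod_{i<j<k}\beta_k/\alpha_i$.

The reproducing kernel bounds $|\phi_j(g)|^2$ by the supremum of $\vol(\Omega)^{-1}\int_\Omega|\phi_j(rg')|^2dr$, over $g'$ at bounded archimedean distance from $g$. Parseval's identity for the two mirabolic groups therefore gives
\[
|\phi_j(g)|^2\ll\frac{\Sigma(g)\Xi^-\Xi^+}{\Sigma^\circ}\sup_{g'}\int|W(\mathbf hg')|^2d\mathbf h.
\]
Here $\mathbf h=\diag(h,1,h')$ is adelic, taken modulo $U_b(\A)\times U_a(\A)$, with $|\det h|\asymp|\det h'|\asymp1$.

On this domain $\Sigma^\circ\asymp\prod_vS_v^\circ(\mathbf hg')$, where $S^\circ_\infty$ is the corresponding product of roots. By \eqref{eq:prod} we may also insert the factor
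\[
\Big(\Xi^-\prod_pp^{-Y_p^-}\prod_{i<j}y_i^i\Big)^{1+\epsilon}\Big(\Xi^+\prod_pp^{-Y_p^+}\prod_{i\geq j}y_i^{n-i}\Big)^\epsilon\asymp1.
\]
We then drop the conditions on the determinants, and the integral becomes an Euler product. The archimedean factor is $O(1)$ by \eqref{eq:arch}. The unramified primes contribute $O(N^\epsilon)$ by \eqref{eq:RS}. The ramified primes contribute $O(N^\epsilon N_1^{a-b})$, by Lemma~\ref{lm:mass} summed over all types.

For $j=n$ we use the exponent $\epsilon$ in place of $1+\epsilon$. The factor at a ramified prime is then at most $\|W_{\pi_p}\|^2\ll1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:global}}

We omit errors $O(\epsilon)$ in exponents. We must show that $\log_N|\phi(g)|^2$ is at most $\frac{(n-1)^2}4$ for odd $n$, and at most $\frac{(n-1)^2+1}4$ for even $n$.

\textbf{Case I: there is no gap.} Up to factors $N^\epsilon$ we have $\beta_k\leq\alpha_{k-2}$ for $k\geq3$ and $\beta_1,\beta_2\leq\alpha_1$. Put $p_m=\log_N(\alpha_{m+1}/\alpha_m)\geq0$. From $N\asymp\prod\alpha_i/\beta_i$ we get $\sum_{m\leq n-3}p_m\leq\frac12$. Moreover, with $j=n$,
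\[
\log_N\Sigma(g)\leq\sum_{m\leq n-3}m(n-2-m)p_m,\qquad\log_N\Xi^-=n-1-\sum_{m<n}mp_m.
\]
Lemma~\ref{lm:L2} gives the exponent $n-1+\frac{(n-3)^2}8$. This is at most $\frac{(n-1)^2}4$ for $n\geq6$.

\smallskip
In the remaining cases let $j$ be a gap closest to $\frac{n+1}2$. If there are two, take one with the larger $x_j$. By duality we may assume that $e=\frac{n+1}2-j\geq0$. The case $e=0$ is Lemma~\ref{lm:centre}, so let $e=\frac{a-b}2>0$.

We evaluate the bound of Lemma~\ref{lm:L2}, using $\log_NN_1\leq\sum_{m<j}x_m$ and
\[
\log_N(\beta_k/\alpha_i)=\sum_{i<m<k}x_m-\sum_{i\leq m<k}z_m.
\]
For $i<j<k$ this quantity is positive, and we keep it as it is. These pairs give $z_m$ the coefficient $-am$ if $m<j$, and $-b(n-m)$ if $m\geq j$. This outweighs the coefficients $2m$ and $n-m$ coming from $(\Xi^-)^2\Xi^+$.

For the other pairs we use the upper bound $\sum_{i<m<k}(x_m-\frac12(z_{m-1}+z_m))$. Each summand is at most $x_m$, and at most $\frac12x_m$ if $m$ is not a gap. Writing $f=m-\frac{n+1}2$, we have $w_m=\frac{(n-1)^2}4-f^2$, and we arrive at
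\begin{equation}\label{eq:C}
\log_N|\phi_j(g)|^2\leq\frac{(n-1)^2}4+\sum_mC_mx_m,\qquad
C_m=\begin{cases}-f^2+2|f|&\text{if }m<j,\\-f^2+f+e&\text{if }m\geq j.\end{cases}
\end{equation}
If $m$ is not a gap, then $C_m$ may be lowered by $\frac12(j-m)(m-1)$ for $m<j$, and by $\frac12(m-j)(n-m)$ for $m>j$. This holds for any gap $j$ to the left of the centre.

\textbf{Case II: $e\geq1$.} We have $C_j=-e^2$, and $C_m\leq0$ for $m<j$ and for $f\geq\max(e,2)$. If $|f|<e$, then $m$ is not a gap and $m\leq n-2$, so $C_m$ may be lowered to $-f^2$.

There remains $f=e$, where $C_m=2e-e^2$. If $m$ is not a gap, this may be lowered to $e-e^2\leq0$. If $m$ is a gap, then $x_m\leq x_j$, and so $C_mx_m+C_jx_j\leq0$. Hence the sum in \eqref{eq:C} is at most $0$.

\textbf{Case III: $e=\frac12$.} Here $j=\frac n2\geq3$ and $C_{j\pm1}=\frac34$, while all other $C_m$ are at most $-\frac14$. So the sum is at most $-\frac14+x_{j-1}+x_{j+1}$, and we need the bound $\frac14$.

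If $j+1$ is a gap, the dual estimate gives $-\frac14+x_j+x_{j+2}$. One of the two expressions is at most $\frac14$.

If $j+1$ is not a gap, then $C_{j+1}$ may be lowered by $1$, which leaves $-\frac14+x_{j-1}$. This suffices if $x_{j-1}\leq\frac12$. If $j-1$ is not a gap, we lower $C_{j-1}$ by $\frac12$ and are again done. Otherwise $j-1$ is a gap with $x_{j-1}>\frac12$, and we apply \eqref{eq:C} there, with $e=\frac32$. Now $x_{j-1}$ has coefficient $-\frac94$ and all other coefficients are at most $\frac74$, so the sum is negative. This completes the proof of the upper bounds.

\smallskip
It remains to show that the exponent for even $n$ is optimal. Fix a totally real cyclic field of degree $n$, and let $\mathfrak P$ lie over an odd prime $p$ which splits completely. Take a character of order $p$ of the units modulo $\mathfrak P^2$. By Dirichlet's unit theorem it extends to a Hecke character of conductor $\mathfrak P^2$ with archimedean components $|\cdot|^{it_k}$, where $\sum t_k=0$ and $t_k=O(1)$.

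Its automorphic induction \cite{AC} is cuspidal and spherical at infinity, has bounded eigenvalue, and has conductor $N\asymp p^2$. At $p$ it satisfies $c(\pi_p)=c(\omega_{\pi_p})=2$. By Theorem~\ref{th:local} its newform satisfies $\|\phi\|_\infty\gg p^{w+1/2}\asymp N^{w/2+1/4}$. \qed

\end{document}
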